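# The cohomology of $\overline M_{0,n}$ is a permutation representation in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cohomology group of the moduli space $\overline M_{0,n}$ of stable pointed rational curves has a basis permuted by the symmetric group $\mathfrak S_n$. This answers a question of Ramadas–Silversmith and Choi–Kiem–Lee. The bases are indexed by explicit $\mathfrak S_n$-sets. The result holds with coefficients in any local ring in which $2$ is a unit, and the hypothesis on $2$ cannot be dropped. We deduce a decomposition of the Chow motive of every Galois twist of $\overline M_{0,n}$, and the permutation property for all spaces of genus zero stable maps to flag varieties.

## 1. Introduction

Li [Li] decomposed the Chow motive of a wonderful compactification by canonical correspondences. His decomposition therefore respects the symmetries of the arrangement being blown up, and he used this to describe the Fulton–MacPherson space $X[n]$ together with its $\mathfrak S_n$-action.

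Another basic wonderful compactification, $\overline M_{0,n}$, has more symmetry than its arrangement. Its construction from $\mathbb P^{n-3}$ singles out one marked point. The resulting basis of the cohomology, due to Yuzvinsky [Yu], is permuted by $\mathfrak S_{n-1}$ but not by $\mathfrak S_n$.

**Question** ([RS, Question 1], [CKL1, Question 1.1(2)]). Is $H^{2d}(\overline M_{0,n},\mathbb Q)$ a permutation representation of $\mathfrak S_n$ for all $n$ and $d$?

### Previous results

The characters can be computed by the methods of Getzler [Ge], Bergström–Minabe [BM] and Choi–Kiem–Lee [CKL1, CKL2], but the formulas involve signs. The following was known about the Question.

* The answer is yes for $d=1$ (Farkas–Gibney [FG]), for $d=2$ (Ramadas–Silversmith [RS]) and for $d=3$ (Choi–Kiem–Lee [CKL1]). By duality it is yes for $d\ge n-6$. It was checked by computer for $n\le10$ [RS].
* The *total* cohomology is a permutation representation. This follows from the invariant full exceptional collection of Castravet and Tevelev [CT]. The resulting basis is not homogeneous.
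* The sum $H^{2d}\oplus H^{2d-2}$ is always a permutation representation [CKL1, Theorem 7.1].

The range $4\le d\le n-7$ is still open in the August 2026 survey [CK].

### New results

Write $A^d$ for the Chow group of codimension $d$. By Keel [Ke], the group $A^d(\overline M_{0,n})$ is free, does not depend on the ground field, and equals $H^{2d}(\overline M_{0,n}(\mathbb C),\mathbb Z)$. The odd cohomology vanishes.

**Theorem 1.1.** *For all $n\ge3$ and $d\ge0$ there is an explicit finite $\mathfrak S_n$-set $\mathcal B_{n,d}$ with the following property. For every commutative local ring $\Lambda$ in which $2$ is a unit,*
$$A^d(\overline M_{0,n})\otimes\Lambda\;\cong\;\Lambda[\mathcal B_{n,d}]$$
*as $\Lambda[\mathfrak S_n]$-modules. In particular, $H^{2d}(\overline M_{0,n},\mathbb Q)$ is a permutation representation for all $n$ and $d$.*

The theorem fails for $\Lambda=\mathbb Z_{(2)}$. For every even $n\ge6$, Hassett, Tschinkel and Zhang found a subgroup $G\subset\mathfrak S_n$ with $H^1(G,A^1(\overline M_{0,n}))=\mathbb Z/2$ [HTZ, Theorem 1], whereas $H^1$ of a permutation lattice vanishes.

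The set $\mathcal B_{n,d}$ is defined in (6.2). We obtain the isomorphism by cancelling direct summands, and we do not give formulas for the individual basis cycles.

**Corollary 1.2.** *Let $K$ be a field and let $Y$ be the twist of $\overline M_{0,n}$ by a continuous homomorphism $\rho:\mathrm{Gal}(K^s/K)\to\mathfrak S_n$. Let $Z_d$ be the finite étale $K$-scheme defined by the action of $\rho$ on $\mathcal B_{n,d}$. Then, in Chow motives over $K$ with rational coefficients,*
$$h(Y)\cong\bigoplus_{d=0}^{n-3}h(Z_d)\otimes\mathbb L^{d}.$$

**Corollary 1.3.** *Let $X=G/P$ be a complex flag variety, $\beta$ a curve class and $n\ge0$. Every rational cohomology group of the Kontsevich space $\overline M_{0,n}(X,\beta)$ is a permutation representation of $\mathfrak S_n$.*

### Outline

In §3 we write $A^d(\overline M_{0,n})$ as the difference of two simple permutation modules, spanned by *forests* and by *even grafts*. In §4 we cancel most of the negative part, in the spirit of the dissymmetry theorem for trees [BLL, §4.1]. In §5 we embed what is left into the positive part, except for terms consisting of three isomorphic trees. In §6 we exchange these terms for other ones by a Fourier transform, and embed those as well.

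## 2. Two lemmas on lattices

A local ring in which $2$ is a unit is a $\mathbb Z_{(p)}$-algebra for some odd prime $p$. Our sets will not depend on $p$. It therefore suffices to prove Theorem 1.1 for $\Lambda=\mathbb Z_{(p)}$ with $p$ odd. We fix this ring, and until §7 all Chow groups have coefficients in it.

For a finite group $G$, a *lattice* is a $\Lambda[G]$-module that is free of finite rank over $\Lambda$.

**Lemma 2.1.** *If $L,L',N$ are lattices and $L\oplus N\cong L'\oplus N$, then $L\cong L'$.*

*Proof.* The Krull–Schmidt theorem for $\mathbb Z_p[G]$-lattices gives an isomorphism $L\otimes\mathbb Z_p\to L'\otimes\mathbb Z_p$. It is an element of $\mathrm{Hom}_G(L,L')\otimes\mathbb Z_p$, so it is congruent modulo $p$ to a $G$-map $L\to L'$. The determinant of that map is a unit. ∎

Thus a lattice is determined by its class in the Grothendieck group $K_\oplus(G)$ of lattices with respect to direct sums. A graded lattice $L$ has the class $[L]=\sum_d[L_d]t^d\in K_\oplus(G)[t]$. If $\Omega$ is a finite $G$-set with an invariant weight function to $\mathbb Z_{\ge0}$, we write $[\Omega]$ for the class of $\Lambda[\Omega]$, graded by weight. Multiplication by $1+t$ is injective on $K_\oplus(G)[t]$.

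A *splitting* of a nonempty finite set $S$ is an unordered pair $\{T,S\setminus T\}$. One of the parts may be empty.

**Lemma 2.2.** *Let $S$ be a nonempty finite set, and let $\iota$ be the involution of $\Lambda[2^S]$ given by complementation. Its $+1$ and $-1$ eigenmodules have bases indexed by the subsets of $S$ of even and of odd cardinality, respectively. The $+1$ eigenmodule also has a basis indexed by the splittings of $S$. All these bases are compatible with bijections $S\to S'$.*

*Proof.* For $U\subseteq S$ put $f_U=\sum_{T\subseteq S}(-1)^{|U\cap T|}\,T$. The matrix $((-1)^{|U\cap T|})$ has square $2^{|S|}\cdot\mathrm{Id}$, so the $f_U$ form a basis. We have $\iota f_U=(-1)^{|U|}f_U$. The elements $T+\iota T$ form a second basis of the $+1$ eigenmodule. ∎

Because of the compatibility with bijections, we may apply this lemma to all members of an equivariant family of sets at once.

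## 3. Forests minus even grafts

### 3.1. Definitions

We define trees and forests recursively.

* A *tree* is either a *leaf*, labelled by a positive integer, or a symbol $[k;T]$, where $T$ is a forest and $1\le k\le|T|-2$. The elements of $T$ are the *children* of $[k;T]$, and $k$ is its *root label*.
* A *forest* is a finite set of trees whose sets of leaves are pairwise disjoint.

Throughout, $|T|$ is the number of trees in $T$, not the number of leaves. The *weight* $w$ is defined by
$$w(\text{leaf})=0,\qquad w([k;T])=k+w(T),\qquad w(T)=\sum_{x\in T}w(x).$$

Fix $n\ge3$. Let $\mathcal F$ be the set of forests with leaf set $[n]=\{1,\dots,n\}$. The group $\mathfrak S_n$ acts on it by relabelling the leaves.

We use the Yuzvinsky basis ([Yu]; see [FY] for integer coefficients). For $J\subsetneq[n]$ with $|J|\ge2$, let $\delta_J$ be the corresponding boundary divisor of $\overline M_{0,n+1}$, and put $\delta_{[n]}=-\psi_{n+1}$. To $F\in\mathcal F$ attach the monomial $\prod\delta_J^{\,k}$, with one factor for each subtree $[k;T]$ occurring in $F$, where $J$ is the leaf set of that subtree. These monomials form a basis of the integral Chow ring of $\overline M_{0,n+1}$. Hence
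$$[A^*(\overline M_{0,n+1})]=[\mathcal F]\quad\text{in }K_\oplus(\mathfrak S_n)[t].\tag{3.1}$$

A *graft* is a triple $(S,T,k)$ with $S\in\mathcal F$, $T\subseteq S$ and $1\le k\le|T|-2$. Its weight is $w(S)+k$. Its *result* is the forest $(S\setminus T)\cup\{[k;T]\}$, which has the same weight, and its *new tree* is $[k;T]$. In this way grafts correspond bijectively to forests in $\mathcal F$ with one distinguished tree that is not a leaf.

A graft is *even* or *odd* according to the parity of $|T|-k$. Put $P=[A^*(\overline M_{0,n})]$.

**Theorem 3.1.** $P=[\mathcal F]-[\text{even grafts}]$.

### 3.2. The universal curve

We work over $\mathbb C$. Write $M=\overline M_{0,n}$, and let $\pi:C=\overline M_{0,n+1}\to M$ be the universal curve. Put
$$N=\bigoplus_{(I,J)}A^*(D_{I|J}).$$
The sum is over *ordered* partitions $[n]=I\sqcup J$ with $|I|,|J|\ge2$, and $D_{I|J}=D_{J|I}\subset M$ is the boundary divisor. Exchanging the two copies of each summand is an involution of $N$. Let $N^\pm$ be its eigenmodules.

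With rational coefficients the next formula is [CKL1, Theorem 4.8]. We give a direct proof that works over $\Lambda$.

**Proposition 3.2.** $[A^*(C)]=(1+t)P+t[N^-]$.

*Proof.* Let $C_I$ be the component of $\pi^{-1}(D_{I|J})$ that carries the markings in $I$. It is flat over $D_{I|J}$. Define $\gamma:N\to A^{*+1}(C)$ on the summand $(I,J)$ by pulling back to $C_I$ and pushing forward to $C$. Let $\omega$ be the first Chern class of the relative dualizing sheaf of $\pi$. Consider the equivariant map
$$\Phi:A^*(M)\oplus A^*(M)\oplus N\to A^*(C),\qquad(a,b,c)\mapsto\pi^*a+\omega\cdot\pi^*b+\gamma(c).$$

We first show that $\Phi$ is surjective. Let $W^\circ\subseteq M$ be the stratum of curves with a given dual tree, and let $W$ be its closure. The irreducible components $C_v$ of $\pi^{-1}(W)$ correspond to the vertices $v$ of the dual tree, and $\pi^*[W]=\sum_v[C_v]$. If an edge induces the partition $(I,J)$, then $\gamma$ sends the class $[W]$ in the summand $(I,J)$ to the sum of the $[C_v]$ on the $I$-side of that edge. Subtracting from $\pi^*[W]$ the branches adjacent to $v$, we see that each $[C_v]$ lies in the image of $\Phi$. So does $\omega\cdot\pi^*[W]$.

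The variety $W^\circ$ is open in an affine space, and $\pi^{-1}(W^\circ)$ is a connected union of copies of $W^\circ\times\mathbb P^1$ glued along sections. Its Chow group is therefore generated by the classes of its components and the class $s$ of a section, all sections being rationally equivalent. Moreover $\omega\cap[\pi^{-1}(W^\circ)]=-2s$, and $2$ is a unit. The localization sequences for the stratification of $C$ by the $\pi^{-1}(W^\circ)$ now show that the classes $[C_v]$ and $\omega\cdot\pi^*[W]$ generate $A^*(C)$. So $\Phi$ is surjective.

Since $\pi^{-1}(D_{I|J})=C_I\cup C_J$, we have $\gamma(N^+)\subseteq\pi^*A^*(M)$. Hence $\Phi$ remains surjective when $N$ is replaced by $N^-$.

By [Ke], the Chow groups of $C$, of $M$ and of the boundary divisors are free, of total rank equal to the topological Euler characteristic. A fibre of $\pi$ with $\nu$ nodes has Euler characteristic $2+\nu$. Thus
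$$\chi(C)=2\chi(M)+\sum_D\chi(D),$$
where $D$ runs over the boundary divisors of $M$. The last sum is the rank of $N^-$. The restricted map is therefore a surjection between free modules of equal rank, and so it is an isomorphism. ∎

### 3.3. Proof of Theorem 3.1

Consider pairs $(S,T)$ with $S\in\mathcal F$ and $T\subseteq S$, weighted by $w(S)$. Let $g_j$ be the class of the set of pairs with $|T|=j$. Let $\ell$ be the class of the set of pairs in which $T$ consists of a single leaf. Then $g_0=[\mathcal F]$. The bijection between grafts and forests with a distinguished non-leaf tree gives
$$g_1=\ell+\sum_{j\ge3}(t+\dots+t^{j-2})\,g_j.\tag{3.2}$$

We have $D_{I|J}=\overline M_{0,I\cup\{\bullet\}}\times\overline M_{0,J\cup\{\bullet\}}$. By the Künneth formula [Ke] and the Yuzvinsky basis, $N$ has a basis indexed by the pairs $(S,T)$ in which both $T$ and $S\setminus T$ have at least two leaves. The involution of $N$ replaces $T$ by $S\setminus T$.

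If we allow all pairs $(S,T)$, the $-1$ eigenmodule has class $\sum_{j\text{ odd}}g_j$, by Lemma 2.2. In each of the additional pairs, exactly one of $T$ and $S\setminus T$ has at most one leaf, because $n\ge3$. So the additional pairs contribute $g_0+\ell$. Using (3.2), we get
$$[N^-]=\sum_{j\text{ odd}}g_j-g_0-\ell=-g_0+\sum_{j\ge3}(\epsilon_j+t+\dots+t^{j-2})\,g_j,$$
where $\epsilon_j=1$ for odd $j$ and $\epsilon_j=0$ for even $j$. For either parity,
$$t\,(\epsilon_j+t+\dots+t^{j-2})=(1+t)\sum_{\substack{1\le k\le j-2\\ k\equiv j\ (2)}}t^k.$$
Proposition 3.2 and (3.1) now give
$$(1+t)P=g_0-t[N^-]=(1+t)\big([\mathcal F]-[\text{even grafts}]\big).$$
Cancelling $1+t$ proves the theorem. ∎

## 4. The first cancellation

The *shape* of a tree is its class up to relabelling of the leaves. The labels $k$ are part of the shape. We order shapes first by number of leaves and then by weight, and we break the remaining ties in any fixed way. For trees $x$ and $y$, the relations $x<y$ and $x\le y$ refer to their shapes, and $x\sim y$ means that the shapes are equal. We use two properties of this order.

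* A tree is strictly larger than each of its children.
* If $x=[k;T]$ with $k\ge2$, then the tree $x^-:=[k-1;T]$ satisfies $x^-<x$.

For a nonempty forest $S$, let $\operatorname{Top}(S)\subseteq S$ be the set of its trees of largest shape. Call $S$ *tied* if $|\operatorname{Top}(S)|\ge2$. Call a graft $(S,T,k)$ *high* if $T$ meets $\operatorname{Top}(S)$, and *low* otherwise. Call a forest in $\mathcal F$ *central* if it is not the result of a high graft. All these notions are $\mathfrak S_n$-invariant.

**Lemma 4.1.**

*(a) A high graft is determined by its result.*

*(b) If $S$ is tied, then the result of a low graft $(S,T,k)$ is central.*

*(c) Suppose that $F\in\mathcal F$ contains two distinct trees, each strictly larger than every child of every tree of $F$. Then $F$ is central.*

*Proof.* The new tree of a high graft has a child that is at least as large as every other tree of the result. This proves (c). It also shows that the new tree is the unique largest tree of the result, which proves (a).

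In (b), the set $S\setminus T$ contains $\operatorname{Top}(S)$, so none of its members is the unique largest tree of the result. A high graft with the same result would therefore have new tree $[k;T]$. It would then equal $(S,T,k)$, which is low. ∎

We define four weighted $\mathfrak S_n$-sets.

* $\mathcal C$ is the set of central forests.
* $\mathcal H$ is the set of high odd grafts $(S,T,k)$ with $S$ tied and $k\ge2$.
* $\mathcal K$ is the set of pairs $(S,\xi)$, of weight $w(S)+1$, where $S\in\mathcal F$ is tied and one of the following holds:
  * $|S|\ge5$, and $\xi$ is a splitting of $S$ with no part of cardinality $0$ or $2$;
  * $|S|=4$, and $\xi$ is a formal symbol $*$.
* $\mathcal L$ is the set of low grafts $(S,T,k)$ with $S$ tied that are even or have $k=1$.

**Proposition 4.2.** $P=[\mathcal C]+[\mathcal H]+[\mathcal K]-[\mathcal L]$.

*Proof.* Lemma 4.1(a) gives $[\mathcal F]=[\mathcal C]+[\text{high grafts}]$. By Theorem 3.1,
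$$P=[\mathcal C]+[\text{high odd grafts}]-[\text{low even grafts}].$$
We divide the grafts in this formula into three groups.

*Grafts with $S$ not tied.* Write $\operatorname{Top}(S)=\{m\}$. For fixed $S$ and $k$, the map $T\mapsto T\cup\{m\}$ sends low even grafts to high odd grafts. It is bijective, because an odd graft has $|T|\ge k+3$, so that $m$ can be removed from it. These terms cancel.

*Grafts with $S$ tied and $k\ge2$.* These contribute $[\mathcal H]$ minus the part of $[\mathcal L]$ with $k\ge2$.

*Grafts with $S$ tied and $k=1$.* Add the low odd grafts to both the positive and the negative term. The negative term becomes the part of $\mathcal L$ with $k=1$. The positive term becomes the set of all odd grafts in this group. For a given $S$, these are the subsets $T\subseteq S$ of even cardinality at least $4$.

There are no such subsets if $|S|\le3$, and there is one if $|S|=4$. Let $|S|\ge5$. By Lemma 2.2, the subsets of even cardinality and the splittings span isomorphic modules. The map $T\mapsto\{T,S\setminus T\}$ is injective on subsets of cardinality $0$ or $2$. Subtracting these subsets from both sides, we find that the positive term has class $[\mathcal K]$. ∎

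The last step is the exchange between the two known permutation bases of $H^2(\overline M_{0,S})$, those of Ramadas and of Farkas–Gibney (see [RS, §1]). Here we apply it with the trees of $S$ as the marked points.

## 5. Embedding the negative terms

For $(S,T,k)\in\mathcal L$ put
$$R=S\setminus T,\qquad x=[k;T],\qquad F=R\cup\{x\},$$
and, when $k\ge2$, put $F^-=R\cup\{x^-\}$. Let $y$ be any member of $\operatorname{Top}(S)$; only its shape will matter. Since $\operatorname{Top}(S)\subseteq R$, we have $|R|\ge2$.

Let $\mathcal X\subseteq\mathcal L$ be the subset on which $|R|=2$ and $x\sim y$. Define
$$\phi:\mathcal L\setminus\mathcal X\longrightarrow\mathcal C\sqcup\mathcal H\sqcup\mathcal K$$
by the following table. Its cases are disjoint and cover $\mathcal L\setminus\mathcal X$.

| Case | Condition | Image |
|---|---|---|
| 1 | $x>y$ | $F\in\mathcal C$ |
| 2 | $x<y$, $\lvert R\rvert=2$ | $F\in\mathcal C$ |
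| 3 | $x\le y$, $\lvert R\rvert\ge3$, $k=1$ | $(S,\{T,R\})\in\mathcal K$ |
| 4 | $x\le y$, $\lvert R\rvert\ge4$, $k\ge2$ | $(F^-,\{\{x^-\},R\})\in\mathcal K$ |
| 5 | $x\le y$, $\lvert R\rvert=3$, $k\ge2$, $\min R\le\max T$ | $(F^-,*)\in\mathcal K$ |
| 6 | $x\le y$, $\lvert R\rvert=3$, $k\ge2$, $\min R>\max T$ | $(S,S,k)\in\mathcal H$ |

**Lemma 5.1.** *The map $\phi$ is well defined, equivariant, weight-preserving and injective.*

*Proof.* Equivariance and preservation of weight are clear from the table. We treat the three targets separately.

*Target $\mathcal C$.* The forest $F$ is central by Lemma 4.1(b). In Case 1, $x$ is its unique largest tree. In Case 2, $F$ is tied and $x$ is its unique smallest tree. So $F$ determines the case and the tree $x$, and hence the graft.

*Target $\mathcal K$.* In Case 3 both parts of the splitting have at least three elements, so the image lies in $\mathcal K$. We recover $T$ as the part that is disjoint from $\operatorname{Top}(S)$.

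In Cases 4 and 5 we have $x^-<x\le y$. Hence $\operatorname{Top}(F^-)=\operatorname{Top}(S)$, the forest $F^-$ is tied, and the image lies in $\mathcal K$. In Case 4 we recover $x^-$ from the singleton part. In Case 5, let $u$ be a smallest tree of $R$. Then
$$u\le\max T<x^-<y.$$
So $F^-$ consists of $u$, $x^-$ and two trees of the shape of $y$, and $x^-$ is its unique second smallest tree. In both cases $F^-$ and $x^-$ determine the graft. The form of $\xi$ distinguishes Cases 3, 4 and 5.

*Target $\mathcal H$.* In Case 6 the graft $(S,T,k)$ is even, because $k\ge2$. Since $|S|=|T|+3$, the graft $(S,S,k)$ is odd. It is also high, so it lies in $\mathcal H$. We recover $R$ as the set of the three largest trees of $S$, which are strictly larger than all the others. ∎

## 6. Three isomorphic trees

An element of $\mathcal X$ amounts to a forest in $\mathcal F$ consisting of three trees
$$x=[k;U],\qquad y=[k;I],\qquad z=[k;J]$$
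of the same shape, where $x$ is distinguished, and where $k=1$ or $k\equiv|U|\pmod2$. The trees $y$ and $z$ are not ordered. We will apply Lemma 2.2 to the set $V=I\sqcup J$ of their children.

Let $\mathcal Z$ be the set of triples $(U,V,k)$ such that:

* $U\sqcup V\in\mathcal F$;
* every shape occurs exactly twice as often in $V$ as in $U$;
* with $r=|U|$, we have $1\le k\le r-2$, and $k=1$ or $k\equiv r\pmod 2$.

Give such a triple the weight $w(U\sqcup V)+3k$. Note that $r\ge3$ and $|V|=2r$.

Call a splitting $\{I,J\}$ of $V$ *balanced* if every shape occurs equally often in $I$ and in $J$. Then $\mathcal X$ is identified with the set of elements of $\mathcal Z$ equipped with a balanced splitting of $V$. In the same way, define three more weighted $\mathfrak S_n$-sets, by equipping an element of $\mathcal Z$ with the following data.

* For $\mathcal Y$: an unbalanced splitting of $V$ into parts of even cardinality.
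* For $\mathcal O$: an unbalanced splitting of $V$ into parts of odd cardinality.
* For $\mathcal Y'$: an *ordered* balanced splitting $(I,J)$ of $V$ into parts of even cardinality.

**Lemma 6.1.** $[\mathcal X]=[\mathcal Y]+[\mathcal Y']-[\mathcal O]$.

*Proof.* The elements of $\mathcal Z$ equipped with an arbitrary splitting of $V$ form a set of class $[\mathcal X]+[\mathcal Y]+[\mathcal O]$.

The two parts of an unbalanced splitting can be told apart equivariantly. Take the largest shape whose multiplicities in the two parts differ, and single out the part in which it occurs more often. Hence the elements of $\mathcal Z$ equipped with a subset of $V$ of even cardinality form a set of class $2[\mathcal Y]+[\mathcal Y']$.

The two classes are equal by Lemma 2.2. ∎

Combining this with Proposition 4.2 gives
$$P=[\mathcal C\sqcup\mathcal H\sqcup\mathcal K]+[\mathcal O]-[(\mathcal L\setminus\mathcal X)\sqcup\mathcal Y\sqcup\mathcal Y'].\tag{6.1}$$

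We now extend $\phi$ to $\mathcal Y\sqcup\mathcal Y'$. In all cases put $x=[k;U]$.

For an element of $\mathcal Y$, name the parts so that $|I|\le|J|$. If $|I|\ge4$, put $a=\min(k,|I|-2)$. Since $|\operatorname{Top}(V)|\ge2$, the conditions $|I|\le2$ and $J\cap\operatorname{Top}(V)=\emptyset$ force $I=\operatorname{Top}(V)$.

For an element of $\mathcal Y'$, put $y=[k;I]$, $z=[k;J]$ and $S=U\cup\{y,z\}$.

| Case | Condition | Image |
|---|---|---|
| 7 | $\mathcal Y$: $\lvert I\rvert\le2$, $J$ meets $\operatorname{Top}(V)$ | $\{x,[2k;J]\}\cup I\in\mathcal C$ |
| 8 | $\mathcal Y$: $\lvert I\rvert\ge4$ | $\{x,[a;I],[2k-a;J]\}\in\mathcal C$ |
| 9 | $\mathcal Y$: $\lvert I\rvert=2$, $I=\operatorname{Top}(V)$, $k\ge2$ | $\{x^-,[2k+1;V]\}\in\mathcal C$ |
| 10 | $\mathcal Y$: $\lvert I\rvert=2$, $I=\operatorname{Top}(V)$, $k=1$ | $(U\sqcup V,V,3)\in\mathcal H$ |
| 11 | $\mathcal Y'$: $k=1$ | $(S,\{\{z\},S\setminus\{z\}\})\in\mathcal K$ |
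| 12 | $\mathcal Y'$: $k\ge2$ | $(S,S\setminus\{z\},k)\in\mathcal H$ |

**Proposition 6.2.** *Cases 1–12 define an equivariant, weight-preserving injection*
$$\phi:(\mathcal L\setminus\mathcal X)\sqcup\mathcal Y\sqcup\mathcal Y'\longrightarrow\mathcal C\sqcup\mathcal H\sqcup\mathcal K.$$

*Proof.* The naming of $I$ and $J$ is ambiguous only when $|I|=|J|=r$. Then $r\ge4$, we are in Case 8, and $a=2k-a=k$. So the image does not depend on the naming. Equivariance is now clear, and every image in Cases 7–12 has weight $w(U\sqcup V)+3k$.

*The new trees exist.* We use $1\le k\le r-2$.

* In Case 7, $2k\le2r-4\le|J|-2$.
* In Cases 9 and 10, $2k+1\le2r-3\le|V|-2$.
* In Case 8, $1\le a\le|I|-2$ and $2k-a\ge1$. If $a=k$, then $2k-a\le r-2\le|J|-2$. If $a=|I|-2$, then $2k-a\le2r-2-|I|=|J|-2$.

*The images lie in the stated sets.* Let $\mu$ be the largest shape in $U\sqcup V$. It occurs in both $U$ and $V$.

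In Cases 7–9, every child of a tree of the image has shape at most $\mu$. At least two trees of the image have a child of shape $\mu$, and so are larger than $\mu$. The image is therefore central, by Lemma 4.1(c).

In Case 10 the forest $U\sqcup V$ is tied, $V$ meets its top, and $|V|-3$ is odd.

In Cases 11 and 12 we have $\operatorname{Top}(S)=\{y,z\}$ and $|S|=r+2\ge5$. This settles Case 11. In Case 12 the graft is high because $y\in S\setminus\{z\}$. It is odd because $|S\setminus\{z\}|=r+1$ and $k\equiv r\pmod2$.

*Injectivity into $\mathcal K$.* The only new case is Case 11. There the splitting has a singleton part that lies in the top of the forest. This does not happen in Cases 3, 4 and 5. The image determines $z$, then $y$ as the other member of $\operatorname{Top}(S)$, and hence $U$, $I$ and $J$.

*Injectivity into $\mathcal H$.* For an image $(S',T',k')$, the number $|S'\setminus T'|$ equals $0$ in Case 6, equals $1$ in Case 12, and equals $r\ge3$ in Case 10. In Case 12 we recover the data as in Case 11. In Case 10 we have $V=T'$, $U=S'\setminus T'$ and $I=\operatorname{Top}(V)$.

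*Injectivity into $\mathcal C$.* List the trees of an image forest in weakly decreasing order. In Cases 1 and 2, the second tree in the list has the same shape as another tree of the forest. We check that this never happens in Cases 7–9.

* In Cases 7 and 9, the two newly formed trees are larger than $\mu$, and any other trees are at most $\mu$. One of the two has $r$ children and the other has at least $2r-2>r$ children, so their shapes differ.
* In Case 8 all three shapes differ, since any coincidence would force $\{I,J\}$ to be balanced.

Thus Cases 7–9 do not overlap with Cases 1 and 2. We distinguish them from each other, and recover the data, by the number of trees in the image.

* *Four trees.* This is Case 7 with $|I|=2$. The two smallest trees form $I$. Of the other two, $x$ is the one with fewer children.
* *Three trees.* This is Case 8. The children of the three trees together form $U\sqcup V$. Since $\{I,J\}$ is unbalanced, $x$ is the only one of the three whose children include exactly one third of the members of $U\sqcup V$ of each shape.
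* *Two trees.* This is Case 7 with $I=\emptyset$, or Case 9. The tree with more children has $V$ as its set of children, and the other has $U$. The root label of the former is $2k$ in Case 7 and $2k+1$ in Case 9. This determines the case and $k$, and then $I=\emptyset$ or $I=\operatorname{Top}(V)$ respectively.

In each situation the image determines $(U,V,k)$ and $\{I,J\}$. Together with Lemma 5.1, this proves injectivity. ∎

### Proof of Theorem 1.1

Define
$$\mathcal B_n=\big((\mathcal C\sqcup\mathcal H\sqcup\mathcal K)\setminus\operatorname{im}\phi\big)\sqcup\mathcal O,\tag{6.2}$$
and let $\mathcal B_{n,d}$ be its part of weight $d$. This $\mathfrak S_n$-set does not depend on $p$. By (6.1) and Proposition 6.2, we have $P=[\mathcal B_n]$. Comparing coefficients of $t^d$ and applying Lemma 2.1 gives
$$A^d(\overline M_{0,n})\otimes\mathbb Z_{(p)}\cong\mathbb Z_{(p)}[\mathcal B_{n,d}]$$
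for every odd prime $p$. The general case follows by extension of scalars. ∎

**Example.** For $n\le8$ the sets $\mathcal L$ and $\mathcal Z$ are empty, so $\mathcal B_n=\mathcal C\sqcup\mathcal H\sqcup\mathcal K$. For $n=8$ and $d=3$ this gives the Betti number $406+29+280=715$.

For $n=9$ and $d=3$, the sets $\mathcal C$, $\mathcal H$, $\mathcal K$ have $4270$, $93$, $4200$ elements, and $\mathcal L=\mathcal X$ has $840$ elements. Lemma 6.1 replaces $\mathcal X$ by $\mathcal Y$ and $\mathcal O$, which have $1344$ and $504$ elements. We obtain
$$|\mathcal B_{9,3}|=4270+93+4200-1344+504=7723=\dim H^6(\overline M_{0,9}).$$
This is the case in which Ramadas and Silversmith found by computer that a graded piece of their natural filtration is not a permutation representation [RS, §1.2].

## 7. Proofs of the corollaries

**Proof of Corollary 1.2.** Let $K'/K$ be a finite Galois extension through whose group $\rho$ factors. Then $Y_{K'}=(\overline M_{0,n})_{K'}$, and the Galois group acts on its Chow ring through $\rho$.

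By Theorem 1.1, $A^*(Y_{K'})_{\mathbb Q}$ has an equivariant homogeneous basis $(e_b)_{b\in\mathcal B_n}$. The dual basis $(e_b^\vee)$ for the intersection pairing is equivariant as well. By Keel's Künneth formula, the class of the diagonal is $\sum_be_b^\vee\times e_b$.

The cycles
$$\sum_{b\in\mathcal B_{n,d}}\{b\}\times e_b\quad\text{on }(Z_d\times Y)_{K'},\qquad\sum_{b\in\mathcal B_{n,d}}e_b^\vee\times\{b\}\quad\text{on }(Y\times Z_d)_{K'}$$
are Galois invariant. Taken over all $d$, they define mutually inverse morphisms between $\bigoplus_dh(Z_d)\otimes\mathbb L^d$ and $h(Y)$ over $K'$. The rational Chow groups of a $K$-variety are the Galois invariants of its rational Chow groups over $K'$. So the cycles, and the identities between their compositions, descend to $K$. ∎

**Proof of Corollary 1.3.** For each $m\ge3$ choose a homogeneous $\mathfrak S_m$-stable basis of $H^*(\overline M_{0,m},\mathbb Q)$. By transport of structure we get a basis of $H^*(\overline M_{0,E},\mathbb Q)$ for every finite set $E$, compatible with all bijections. For $|E|\le2$ we let $\overline M_{0,E}$ be a point, with basis $1$.

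The space $Q=\overline M_{0,n}(X,\beta)$ is projective and is the coarse space of a smooth Deligne–Mumford stack [FP]. A maximal torus of $G$ acts on $Q$, commuting with $\mathfrak S_n$. This torus has finitely many fixed points and one-dimensional orbits on $X$, so Kontsevich's description of the fixed locus applies [Ko].

The components $Q_\Gamma$ of the fixed locus are indexed by isomorphism classes of decorated trees $\Gamma$ with $n$ labelled legs. The vertices are decorated by fixed points of $X$, and the edges by invariant curves and covering degrees. If $E(v)$ is the set of edges and legs at a vertex $v$, then
$$H^*(Q_\Gamma,\mathbb Q)=\Big(\bigotimes_vH^*(\overline M_{0,E(v)},\mathbb Q)\Big)^{\operatorname{Aut}\Gamma}.$$
The group $\operatorname{Aut}\Gamma$ permutes the tensor product of our bases, so the orbit sums form a basis of $H^*(Q_\Gamma,\mathbb Q)$. The union of these bases over all $\Gamma$ is permuted by $\mathfrak S_n$.

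Choose a one-parameter subgroup with the same fixed locus on $Q$. We use the Białynicki-Birula theorem for smooth proper Deligne–Mumford stacks with projective coarse space ([AHR]; see also [Op, Sk]). It says that the attracting sets $Q_\Gamma^+$ are locally closed, partition $Q$, and are, on the level of stacks, affine space fibrations over the fixed components. If $d_\Gamma$ is the fibre dimension, then
$$H^i_c(Q_\Gamma^+,\mathbb Q)\cong H^{i-2d_\Gamma}(Q_\Gamma,\mathbb Q),$$
compatibly with $\mathfrak S_n$.

Order the attracting sets by the weights, on the fixed components, of an ample line bundle linearized for the torus and for $\mathfrak S_n$. This gives an $\mathfrak S_n$-invariant filtration of $Q$ by closed subsets. All the groups above vanish in odd degrees, so the long exact sequences of the filtration break into short exact sequences. By Maschke's theorem,
$$H^i(Q,\mathbb Q)\cong\bigoplus_\Gamma H^{i-2d_\Gamma}(Q_\Gamma,\mathbb Q)$$
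as $\mathfrak S_n$-modules. The right side is a permutation representation. ∎

## References

[AHR] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020), 675–738.

[BLL] F. Bergeron, G. Labelle, P. Leroux, *Combinatorial species and tree-like structures*, Cambridge University Press, 1998.

[BM] J. Bergström, S. Minabe, *On the cohomology of moduli spaces of (weighted) stable rational curves*, arXiv:1111.6438.

[CT] A.-M. Castravet, J. Tevelev, *Derived category of moduli of pointed curves II*, arXiv:2002.02889.

[CK] J. Choi, Y.-H. Kiem, *Cohomology of moduli spaces of pointed curves*, arXiv:2608.24052.

[CKL1] J. Choi, Y.-H. Kiem, D. Lee, *Representations on the cohomology of $\overline{\mathcal M}_{0,n}$*, arXiv:2203.05883.

[CKL2] J. Choi, Y.-H. Kiem, D. Lee, *Recursive algorithm and log-concavity of representations on the cohomology of $\overline{\mathcal M}_{0,n}$*, arXiv:2408.10728.

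[FG] G. Farkas, A. Gibney, *The Mori cones of moduli spaces of pointed curves of small genus*, Trans. Amer. Math. Soc. 355 (2003).

[FY] E. M. Feichtner, S. Yuzvinsky, *Chow rings of toric varieties defined by atomic lattices*, Invent. Math. 155 (2004).

[FP] W. Fulton, R. Pandharipande, *Notes on stable maps and quantum cohomology*, in Algebraic Geometry, Santa Cruz 1995, Amer. Math. Soc., 1997.

[Ge] E. Getzler, *Operads and moduli spaces of genus 0 Riemann surfaces*, in The Moduli Space of Curves, Birkhäuser, 1995.

[HTZ] B. Hassett, Yu. Tschinkel, Zh. Zhang, *Rationality of forms of $\overline{\mathcal M}_{0,n}$*, arXiv:2402.03062.

[Ke] S. Keel, *Intersection theory of moduli space of stable $n$-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992), 545–574.

[Ko] M. Kontsevich, *Enumeration of rational curves via torus actions*, in The Moduli Space of Curves, Birkhäuser, 1995.

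[Li] L. Li, *Chow motive of Fulton–MacPherson configuration spaces and wonderful compactifications*, Michigan Math. J. 58 (2009).

[Op] D. Oprea, *Tautological classes on the moduli spaces of stable maps to $\mathbb P^r$ via torus actions*, Adv. Math. 207 (2006).

[RS] R. Ramadas, R. Silversmith, *Two-dimensional cycle classes on $\overline{\mathcal M}_{0,n}$*, arXiv:2004.05491.

[Sk] J. Skowera, *Białynicki-Birula decomposition of Deligne–Mumford stacks*, Proc. Amer. Math. Soc. 141 (2013), 1933–1937.

[Yu] S. Yuzvinsky, *Cohomology bases for the De Concini–Procesi models of hyperplane arrangements and sums over trees*, Invent. Math. 127 (1997).
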